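\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cores}

\begin{document}

\title[Zero-cycles and the descent conjecture]
{Zero-cycles on fibrations over homogeneous spaces and the descent conjecture}
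\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{Key words}: zero-cycle, Brauer--Manin obstruction, fibration method, descent, homogeneous space}
\thanks{\textit{AMS classification}: 14G12 (11G35, 14C25, 14M17)}

\maketitle

{\small
\textsc{Abstract.}
We prove that the fibration method for zero-cycles over number fields works when the base is an arbitrary homogeneous space of a connected linear algebraic group.

We deduce the zero-cycle form of the descent conjecture for every linear algebraic group, finite groups included. It states that if the twists of a rationally connected torsor satisfy the local-global conjecture for zero-cycles over all finite extensions, then so does its base.

\medskip
\textsc{Résumé.}
La méthode des fibrations pour les zéro-cycles s'applique au-dessus de tout espace homogène d'un groupe linéaire connexe sur un corps de nombres. Il en résulte la conjecture de descente pour les zéro-cycles, sous un groupe algébrique linéaire quelconque.
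}

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a number field $k$. A conjecture of Colliot-Thélène and Sansuc \cite{CTS81} and of Kato and Saito \cite{KS}, see also \cite{CT95} and \cite{Wit12}, predicts that the Brauer--Manin pairing determines which families of local zero-cycles can be approximated by global ones. It is known as Conjecture (E), and we recall it in \S\ref{ss:E}. Two methods are available for deducing it for one variety from its validity for others.

\begin{itemize}
\item[-]
The \emph{fibration method} passes from the fibres of a morphism $X\to B$ to $X$. For zero-cycles it originates in Salberger's work on conic bundles \cite{Sal}. Harpaz and Wittenberg \cite{HW16} established it for arbitrary rationally connected fibres when $B$ is a projective space, a curve satisfying (E), or a product of the two. They then proved (E) for all homogeneous spaces of connected linear groups \cite{HW20}. Such spaces may therefore serve as fibres. These theorems do not say that they may serve as bases.

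\item[-]
The \emph{descent method} passes from the twists of a torsor $Y\to X$ under a linear algebraic group $G$ to $X$. Wittenberg's descent conjecture \cite{WitPC} asserts that it always works for rational points when $Y$ is rationally connected. It is known for tori \cite{HW20}, for connected groups by work of Linh \cite{Linh} (see also \cite{Tian}), and for supersolvable finite groups \cite{HW24}; for solvable groups, see Demeio \cite{Dem}. Linh also proved the corresponding statement for zero-cycles when $G$ is connected. On the side of finite groups, Balestrieri \cite{Bal} recently transferred (E) from a variety to its symmetric powers.
\end{itemize}

In this paper we allow any homogeneous space as the base of a fibration, and we settle the descent conjecture for zero-cycles with no restriction on the group. In the statements below, a variety is said to satisfy (E), or to be rationally connected, if this is true of a smooth projective model.

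\begin{thmA}[Theorem \ref{t:hom}]
Let $B$ be a homogeneous space of a connected linear algebraic group over a number field $k$. Let $X\to B$ be a dominant morphism of $k$-varieties with rationally connected generic fibre.

Suppose that there is a dense open subset $U\subset B$ such that, for every finite extension $L/k$ and every $b\in U(L)$, the fibre $X_b$ satisfies \textup{(E)}.

Then $X$ satisfies \textup{(E)}.
\end{thmA}

The stabilizers are arbitrary, and $B$ need not have a rational point.

\begin{thmB}[Theorem \ref{t:descent}]
Let $G$ be a linear algebraic group over a number field $k$. Let $Y\to X$ be a $G$-torsor over a smooth geometrically integral $k$-variety.

Suppose that

- $Y$ is rationally connected,

- for every finite extension $L/k$, every twist of $Y_L$ by a $G$-torsor over $L$ satisfies \textup{(E)}.

Then $X$ satisfies \textup{(E)}.
\end{thmB}

\begin{thmC}[Theorem \ref{t:towers}]
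Let $B=B_r\to\cdots\to B_1\to B_0$ be dominant morphisms of varieties over a number field $k$.

Suppose that

- the generic fibre of each $B_i\to B_{i-1}$ is birational to a homogeneous space of a connected linear algebraic group,

- $B_0$ is $\Spec k$, or a smooth projective geometrically connected curve whose Jacobian has finite Tate--Shafarevich group.

Then the statement of Theorem A holds over the base $B$.
\end{thmC}

\begin{corD}[Corollaries \ref{c:towers}, \ref{c:biquot}, \ref{c:hyp}]
Conjecture \textup{(E)} holds for
\begin{itemize}
\item[-] iterated fibrations in homogeneous spaces of connected linear groups,
\item[-] quotients of such a homogeneous space by a subgroup acting generically freely,
\item[-] quotients of a smooth hypersurface of degree $d\geqslant 3$ in more than $(d-1)2^d$ variables by a finite group of projective transformations.
\end{itemize}
\end{corD}

The essential new case of Theorem A is $B=\GL_n/F$ with $F$ finite, and that of Theorem B is the case of a finite group. We reduce all the other cases to these, so that Linh's theorem on zero-cycles is recovered along the way. Under the stronger hypothesis that the twists satisfy weak approximation with Brauer--Manin obstruction for \emph{rational points}, the finite case of Theorem B is accessible by the methods of \cite{HW20} and \cite{HW24}. Here only the conjecture for zero-cycles is assumed.

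We study the class of all bases over which the fibration method works, and show that it is stable under three operations. The first is the formation of towers. This is the induction on the base used for zero-cycles by Liang \cite[\S3]{Lia14}, following Harari's method \cite{Har} for rational points. The second is restriction and corestriction along covers of coprime degrees. Its combination with Sylow subgroups is taken from \cite{HW20}. The third allows us to assume that the base has a rational point, and is needed because the dévissage of a group produces pointless fibres. The arithmetic input consists of three published theorems, stated in \S\ref{ss:known}.

Section \ref{s:notation} collects the preliminaries. The three operations are the subject of \S\ref{s:adm}. Theorems A, B and C are proved in \S\ref{s:hom}, and \S\ref{s:appl} contains the applications.

\section{Notation and reminders}\label{s:notation}

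Throughout, $k$ is a number field, $\Omega_k$ is its set of places and $\bar k$ is an algebraic closure. A \emph{variety} is an integral quasi-projective scheme over a field. We write $X_v=X\times_kk_v$. Linear algebraic groups are not assumed connected.

\subsection{Conjecture (E)}\label{ss:E}

Let $X$ be a smooth projective $k$-variety. For a finite place $v$, put $\CH_0'(X_v)=\CH_0(X_v)$. For an infinite place, let $\CH_0'(X_v)$ be the cokernel of the norm map $\CH_0(X_{\bar k_v})\to\CH_0(X_v)$; this group is killed by $2$. Put
$$\CH_{0,\mathbb A}(X)=\prod_{v\in\Omega_k}\CH_0'(X_v),$$
and write $\widehat M=\varprojlim_nM/nM$ for an abelian group $M$. The sum of the local invariants of the evaluation pairings $\langle\cdot,\cdot\rangle:\CH_0(X_v)\times\Br(X)\to\Br(k_v)$ gives a complex
$$\widehat{\CH_0(X)}\longrightarrow\widehat{\CH_{0,\mathbb A}(X)}\longrightarrow\Hom(\Br(X),\Q/\Z).$$
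We denote its homology group by $h(X)$. By definition, $X$ \emph{satisfies} (E) if $h(X)=0$; see \cite[\S1.1]{Wit12}. Class field theory shows that $\Spec k$ satisfies (E).

The groups $\CH_0$ and $\Br$ are birational invariants of smooth projective varieties. We may therefore define $h(X)$ for any $k$-variety by means of a smooth projective model. A variety over a finite extension $K/k$ gives the same complex whether it is regarded over $K$ or over $k$.

We shall use the moving lemma: on a smooth projective variety in characteristic zero, every zero-cycle is rationally equivalent to one supported in a given dense open subset \cite[\S3]{CT05}.

\subsection{Rationally connected varieties}\label{ss:RC}

A variety is \emph{rationally connected} if it is geometrically integral and a smooth projective model becomes rationally connected over an algebraic closure. Homogeneous spaces of connected linear groups have this property, since they are geometrically unirational.

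In this paper, a \emph{fibration} is a dominant morphism $X\to B$ of varieties whose generic fibre is rationally connected. By Graber, Harris and Starr \cite[Corollary 1.3]{GHS}, a composite of fibrations is a fibration. In particular, $X$ is rationally connected if $B$ is.

After shrinking $B$ and replacing $X$ by a birational variety, any fibration becomes a smooth projective morphism of smooth varieties with all fibres rationally connected. This follows from resolution of singularities and \cite[IV.3.11]{Kol}. We then say that the fibration is in \emph{smooth form}.

Let $X$ be a smooth projective rationally connected $k$-variety. We write (W) for weak approximation with Brauer--Manin obstruction in degree $1$:
\begin{itemize}
\item[(W)] for every family $(z_v)_{v\in\Omega_k}$ of local zero-cycles of degree $1$ orthogonal to $\Br(X)$, every $n\geqslant1$ and every finite $S\subset\Omega_k$, there is a zero-cycle $z$ of degree $1$ on $X$ with $z=z_v$ in $\CH_0(X_v)/n$ for all $v\in S$.
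\end{itemize}
The next lemma is standard.

\begin{lem}\label{l:EW}
If a smooth projective rationally connected $k$-variety satisfies \textup{(E)}, it satisfies \textup{(W)}.
\end{lem}

\begin{proof}
Let $Q$ be a closed point of the variety $X$, of degree $\delta$. By (E), there is $y\in\CH_0(X)$ congruent to $(z_v)$ modulo $2n\delta$ in $\CH_{0,\mathbb A}(X)$. Looking at one finite place gives $\deg y\equiv1\pmod{2n\delta}$. The cycle $z=y-\frac{\deg y-1}{\delta}Q$ has degree $1$ and is congruent to $(z_v)$ modulo $2n$. This settles the finite places. At an infinite place, $z-z_v$ is then the norm of a class of degree $0$ in $\CH_0(X_{\bar k_v})$. Such a class vanishes because $X$ is rationally connected.
\end{proof}

\subsection{Three known theorems}\label{ss:known}

\begin{thm}[{Harpaz--Wittenberg \cite[Corollary 8.4]{HW16}}]\label{t:HW16}
Let $C$ be a smooth projective geometrically connected curve over $k$ satisfying \textup{(E)}, and let $X\to C$ be a fibration. If $X_c$ satisfies \textup{(E)} for all but finitely many closed points $c\in C$, then $X$ satisfies \textup{(E)}.
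\end{thm}

The curve $C$ satisfies (E) if $C=\P^1$, and more generally if its Jacobian has finite Tate--Shafarevich group (Saito \cite{Saito}; see \cite[\S1.1]{Wit12}).

\begin{thm}[{Liang \cite[Theorems A and B]{Lia13}}]\label{t:Liang}
Let $X$ be a smooth projective rationally connected $k$-variety. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $X_L$ satisfies \textup{(W)} for every finite extension $L/k$;
\item[(ii)] $X(L)$ is dense in the Brauer--Manin set of $X_L$ for every finite extension $L/k$.
\end{itemize}
Then $X$ satisfies \textup{(E)}.
\end{thm}

\begin{thm}[{Harpaz--Wittenberg \cite[Théorème A]{HW20}}]\label{t:HW20}
Every homogeneous space of a connected linear algebraic group over a number field satisfies \textup{(E)}.
\end{thm}

\subsection{A transfer lemma}

The following is a form of the restriction--corestriction argument of \cite{HW20}.

\begin{lem}\label{l:transfer}
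Let $g:X'\to X$ be a dominant morphism of smooth $k$-varieties whose generic fibre has a closed point of degree $d$. If $X'$ satisfies \textup{(E)}, then $d\cdot h(X)=0$.
\end{lem}

\begin{proof}
After compactifying, we may assume that $X$ and $X'$ are projective. Let $j:Z\to X'$ be a desingularization of the closure of the given point, and put $q=g\circ j$. The morphism $q$ is generically finite of degree $d$. Hence $q_*q^*=d$ on $\CH_0$, over every extension of $k$.

Corestriction $\Br(k(Z))\to\Br(k(X))$ preserves unramified classes, so by purity it induces $\cores:\Br(Z)\to\Br(X)$. For $z_v\in\CH_0(X_v)$ and $\beta\in\Br(Z)$ we have
$$\langle q^*z_v,\beta\rangle=\langle z_v,\cores\beta\rangle .$$
Indeed, we may move $z_v$ into an open subset above which $q$ is finite étale, and there the formula expresses the compatibility of corestriction with base change.

The maps $q^*$, $j_*$ and $g_*$ pass to the modified and completed groups. Let $z\in\widehat{\CH_{0,\mathbb A}(X)}$ be orthogonal to $\Br(X)$. Then $q^*z$ is orthogonal to $\Br(Z)$, so $j_*q^*z$ is orthogonal to $\Br(X')$. By hypothesis it comes from $\widehat{\CH_0(X')}$. Thus $dz=g_*j_*q^*z$ comes from $\widehat{\CH_0(X)}$.
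\end{proof}

\section{Admissible bases}\label{s:adm}

We first give a name to the property that Theorem A asserts of homogeneous spaces.

\begin{defn}
A fibration $X\to B$ over $k$ is an \emph{\textup{(E)}-fibration} if there is a dense open subset $U\subset B$ such that $X_b$ satisfies (E) for every finite extension $L/k$ and every $b\in U(L)$.

A rationally connected $k$-variety $B$ is \emph{admissible} if, for every finite extension $K/k$, the total space of every (E)-fibration over $B_K$ satisfies (E).
\end{defn}

Two fibrations with the same extension of function fields have birational fibres above a dense open subset. Hence both notions are birational, and an (E)-fibration can be put in smooth form with $U=B$. Both notions are stable under finite extension of $k$. The identity map is an (E)-fibration, so an admissible variety satisfies (E).

\subsection{Towers}

\begin{prop}\label{p:towers}
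Let $B\to B'$ be a fibration with $B'$ admissible. Suppose that there is a dense open subset $U'\subset B'$ such that the $L$-variety $B_b$ is admissible for every finite extension $L/k$ and every $b\in U'(L)$. Then $B$ is admissible.
\end{prop}

\begin{proof}
The variety $B$ is rationally connected. The hypotheses survive finite extension of $k$, so it is enough to consider an (E)-fibration $X\to B$ over $k$. Shrinking $B$, we put it in smooth form with $U=B$. The new $B$ still meets the fibres above a dense open subset of $B'$ in dense open subsets, so the hypothesis is preserved after shrinking $U'$.

The composite $X\to B'$ is a fibration. Let $b\in U'(L)$. The fibres of $X_b\to B_b$ are fibres of $X\to B$, so $X_b\to B_b$ is an (E)-fibration. Since $B_b$ is admissible, $X_b$ satisfies (E). Therefore $X\to B'$ is an (E)-fibration, and $X$ satisfies (E).
\end{proof}

\subsection{Covers of coprime degrees}

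\begin{prop}\label{p:covers}
Let $B$ be a smooth rationally connected $k$-variety. Suppose that for every prime $p$ there exist
\begin{itemize}
\item[-] a finite extension $k'/k$ of degree prime to $p$,
\item[-] a smooth admissible $k'$-variety $B'$,
\item[-] a dominant $k'$-morphism $B'\to B_{k'}$ whose generic fibre has a closed point of degree prime to $p$.
\end{itemize}
Then $B$ is admissible.
\end{prop}

\begin{proof}
A scheme with a closed point of degree prime to $p$ still has one after any extension of the ground field. Applying this to $\Spec k'$ and to the generic fibre of $B'\to B_{k'}$, we see that the hypothesis is inherited by $B_K$ for every finite $K/k$. It is thus enough to consider an (E)-fibration $X\to B$ over $k$. We put it in smooth form with $U=B$, and shrink each $B'$ accordingly.

Fix $p$, and let $X'=X\times_BB'$. This is a smooth geometrically integral $k'$-variety. The fibres of $X'\to B'$ are fibres of $X\to B$, so it is an (E)-fibration, and $X'$ satisfies (E).

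The generic fibre of the $k$-morphism $B'\to B$ has a closed point of degree prime to $p$. The generic fibre of $X'\to X$ is obtained from it by extending scalars to $k(X)$, so it has one as well. By Lemma \ref{l:transfer}, $h(X)$ is killed by an integer prime to $p$. Since this holds for every $p$, we get $h(X)=0$.
\end{proof}

\begin{cor}\label{c:basic}\leavevmode
\begin{itemize}
\item[(i)] Products of admissible varieties are admissible, and so are $k$-rational varieties.
\item[(ii)] Let $B'\to B$ be a dominant morphism of smooth $k$-varieties with a rational section. If $B'$ is admissible, so is $B$.
\item[(iii)] Admissibility is a stable birational invariant.
\end{itemize}
\end{cor}

\begin{proof}
Products are covered by Proposition \ref{p:towers}. The line $\P^1$ is admissible by Theorem \ref{t:HW16}, hence so is $(\P^1)^n$. This proves (i). Assertion (ii) is Proposition \ref{p:covers} with $k'=k$ for all $p$, and (iii) follows from (i) and (ii).
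\end{proof}

\subsection{Bases without a rational point}

\begin{prop}\label{p:point}
Let $B$ be a smooth rationally connected $k$-variety. Suppose that for every finite extension $K/k$,
\begin{itemize}
\item[-] $B_K$ satisfies \textup{(E)},
\item[-] $B_K$ is admissible if $B(K)\neq\emptyset$.
\end{itemize}
Then $B$ is admissible.
\end{prop}

\begin{proof}
Once more it is enough to consider an (E)-fibration over $k$. We choose a model $f:X\to B^c$ of it, where $B^c$ is a smooth projective compactification of $B$ and $X$ is smooth and projective. The variety $X$ is rationally connected. By Theorem \ref{t:Liang}(i), it suffices to show that $X_L$ satisfies (W) for every finite extension $L/k$.

If $X_L$ carries no family of local zero-cycles of degree $1$ orthogonal to $\Br(X_L)$, there is nothing to prove. Otherwise, the image of such a family under $f_*$ is orthogonal to $\Br(B^c_L)$. By Lemma \ref{l:EW}, $B^c_L$ has a zero-cycle of degree $1$, which we may move into $B_L$.

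For each prime $p$ there is therefore an extension $L'/L$ of degree prime to $p$ with $B(L')\neq\emptyset$. By hypothesis $B_{L'}$ is admissible. Proposition \ref{p:covers}, applied over $L$ with $B'=B_{L'}$, shows that $B_L$ is admissible. Hence $X_L$ satisfies (E), and therefore (W) by Lemma \ref{l:EW}.
\end{proof}

By Theorem \ref{t:HW20}, the first hypothesis of Proposition \ref{p:point} is automatic for homogeneous spaces of connected linear groups. We shall use this without further comment.

\section{Fibrations over homogeneous spaces}\label{s:hom}

Each result of this section is proved over all number fields at once. It may thus be applied over finite extensions of $k$ in the proofs that follow it.

\subsection{Twists}\label{ss:twists}

Let $G$ be a linear algebraic group over $k$. Choose an embedding $G\subset\GL_n$ and put $B_G=\GL_n/G$.

Let $Y\to X$ be a right $G$-torsor over a smooth geometrically integral $k$-variety. If $P$ is a right $G$-torsor over an extension $L$ of $k$, the \emph{twist} of $Y$ by $P$ is
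$${}_PY=(Y_L\times_LP)/G,$$
where $G$ acts diagonally. It is affine over $X_L$, and it becomes isomorphic to $Y$ over an algebraic closure of $L$. The twists fit into the usual family
\begin{equation}\label{e:W}
X\longleftarrow W=(Y\times\GL_n)/G\longrightarrow B_G .
\end{equation}
The fibre of the right-hand map above $b\in B_G(L)$ is ${}_{P_b}Y$, where $P_b$ is the fibre of $\GL_n\to B_G$ above $b$. The left-hand map is a $\GL_n$-torsor for the action by left translation. By Hilbert's Theorem 90 it has a rational section, and $W$ is birational to $X\times\GL_n$.

Take in particular $Y=\GL_m$, for a second embedding $G\subset\GL_m$. Both maps in \eqref{e:W} are then torsors under general linear groups. So the stable birational class of $B_G$, and hence its admissibility, does not depend on the embedding.

\begin{lem}\label{l:twist}
Suppose that $Y$ is rationally connected, that $B_G$ is admissible, and that all twists of $Y$ over finite extensions of $k$ are admissible. Then $X$ is admissible.
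\end{lem}

\begin{proof}
Proposition \ref{p:towers}, applied to $W\to B_G$, shows that $W$ is admissible. We conclude by Corollary \ref{c:basic}(ii).
\end{proof}

\begin{lem}\label{l:ext}
Let $N$ be a normal subgroup of $G$. Suppose that $B_{G/N}$ is admissible, and that $B_{N'}$ is admissible for every form $N'$ of $N$ over a finite extension of $k$. Then $B_G$ is admissible.
\end{lem}

\begin{proof}
We apply Lemma \ref{l:twist} to the $G/N$-torsor $\GL_n/N\to\GL_n/G$. Left translation by $\GL_n$ commutes with the action of $G/N$. A twist $V$ of $\GL_n/N$ is therefore a homogeneous space of $\GL_n$, whose geometric stabilizers are conjugate to $N$. If $V$ has a point over a finite extension $K$ of its field of definition, then $V_K\simeq B_{N'}$ for a $K$-form $N'$ of $N$, and $V_K$ is admissible. By Proposition \ref{p:point}, $V$ is admissible.
\end{proof}

\subsection{Case where the stabilizer is finite}

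\begin{prop}\label{p:finite}
For every finite algebraic group $F$ over $k$, the variety $B_F$ is admissible.
\end{prop}

\begin{proof}
\emph{Step 1: groups of prime order.}
Suppose that $F$ has prime order $\ell$. We check the hypothesis of Proposition \ref{p:covers}. For $p\neq\ell$, we use the cover $\GL_n\to B_F$, which has degree $\ell$. For $p=\ell$, we use an extension $k'/k$ of degree dividing $\ell-1$ over which $F\simeq\mu_\ell$. The variety $(B_F)_{k'}$ is stably birational to $\Gm/\mu_\ell\simeq\Gm$, so it is admissible.

\emph{Step 2: $p$-groups on which Galois acts through a $p$-group.}
Suppose that $F(\bar k)$ and the image $\Gamma$ of $\mathrm{Gal}(\bar k/k)$ in $\mathrm{Aut}(F(\bar k))$ are both $p$-groups. We argue by induction on the order of $F$. If $F=1$, then $B_F$ is rational.

Otherwise $F(\bar k)$ is a nontrivial normal subgroup of the $p$-group $F(\bar k)\rtimes\Gamma$, so it meets the centre nontrivially. This gives a normal $k$-subgroup $N\subset F$ of order $p$. The variety $B_{F/N}$ is admissible by induction, and Step 1 applies to all forms of $N$. Lemma \ref{l:ext} shows that $B_F$ is admissible.

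\emph{Step 3: arbitrary finite groups.}
Let $\Gamma$ be as above, and let $p$ be a prime. Choose a Sylow $p$-subgroup $\Gamma_p\subset\Gamma$, and let $k'/k$ be the corresponding extension. Its degree is prime to $p$. The number of Sylow $p$-subgroups of $F(\bar k)$ is prime to $p$, so one of them is stable under $\Gamma_p$. It defines a $k'$-subgroup $F_p\subset F_{k'}$.

By Step 2, $\GL_{n,k'}/F_p$ is admissible. The morphism $\GL_{n,k'}/F_p\to(B_F)_{k'}$ is finite étale of degree prime to $p$. We conclude by Proposition \ref{p:covers}.
\end{proof}

\subsection{Case where the base is a principal homogeneous space}

\begin{prop}\label{p:groups}
Every torsor over $k$ under a connected linear algebraic group is admissible.
\end{prop}

\begin{proof}
By Proposition \ref{p:point}, it is enough to show that the underlying variety of a connected linear group $H$ is admissible.

\emph{Step 1: tori.}
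Let $T$ be a torus. By Ono's lemma \cite[Theorem 1.5.1]{Ono}, a consequence of Artin's induction theorem, there are an integer $m\geqslant1$, quasi-trivial tori $Q_1$ and $Q_2$, and an isogeny
$$Q_2\longrightarrow T^m\times Q_1 .$$
This is a torsor under a finite group $F$, and $B_F$ is admissible by Proposition \ref{p:finite}. Its twists are torsors under $Q_2$. They are trivial by Hilbert's Theorem 90, hence rational. By Lemma \ref{l:twist}, $T^m\times Q_1$ is admissible. Its first projection to $T$ has a section, so $T$ is admissible.

\emph{Step 2: reductive groups.}
Suppose that $H$ is reductive. The variety $\mathcal T$ of its maximal tori is $k$-rational, by a theorem of Chevalley (\cite{Che}; see \cite[\S4.1]{Vos}). Consider
$$H'=\{(T,x)\in\mathcal T\times H : x\in T\}.$$
The fibres of $H'\to\mathcal T$ are tori, so $H'$ is admissible by Step 1 and Proposition \ref{p:towers}. A regular semisimple element lies in exactly one maximal torus, so $H'\to H$ is birational.

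\emph{Step 3: the general case.}
Let $R$ be the unipotent radical of $H$. The fibres of $H\to H/R$ are affine spaces. We conclude by Step 2 and Proposition \ref{p:towers}.
\end{proof}

\subsection{Case where the stabilizer is arbitrary}

\begin{prop}\label{p:BG}
For every linear algebraic group $G$ over $k$, the variety $B_G$ is admissible.
\end{prop}

\begin{proof}
\emph{Step 1: unipotent groups and quasi-trivial tori.}
In these cases all $G$-torsors over extensions of $k$ are trivial. Thus $\GL_n\to B_G$ has a rational section, and Corollary \ref{c:basic}(ii) applies.

\emph{Step 2: tori.}
Let $T$ be a torus. Choose embeddings $T\subset Q\subset\GL_n$ with $Q$ a quasi-trivial torus. The $Q$-torsor $\GL_n\to B_Q$ is generically trivial, so $B_T$ is birational to $B_Q\times(Q/T)$. This product is admissible by Step 1 and Proposition \ref{p:groups}.

\emph{Step 3: the general case.}
Let $T$ be a maximal torus of $G$, and let $N$ be its normalizer in $G$. The group $N/T$ contains no nontrivial torus, so its identity component is unipotent. By Step 1, Proposition \ref{p:finite} and Lemma \ref{l:ext}, $B_{N/T}$ is admissible. By Step 2 and Lemma \ref{l:ext}, so is $B_N$.

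Let $P$ be the generic fibre of $\GL_n\to B_G$. The generic fibre of $B_N\to B_G$ is $P/N$. As maximal tori are geometrically conjugate, this is the variety of maximal tori of the linear group $\mathrm{Aut}_G(P)$ over $k(B_G)$. It has a rational point by \cite[Theorem 18.2]{Borel}. We conclude by Corollary \ref{c:basic}(ii).
\end{proof}

\begin{thm}\label{t:hom}
Every homogeneous space of a connected linear algebraic group over $k$ is admissible.
\end{thm}

\begin{proof}
By Proposition \ref{p:point}, it is enough to treat the spaces with a rational point. These are of the form $H/G$, with $H$ connected and $G\subset H$ a closed subgroup. The twists of the $G$-torsor $H\to H/G$ are torsors under $H$, acting by left translation. They are admissible by Proposition \ref{p:groups}, and $B_G$ is admissible by Proposition \ref{p:BG}. Lemma \ref{l:twist} gives the result.
\end{proof}

This proves Theorem A. Theorem C is the following consequence.

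\begin{thm}\label{t:towers}
Let $B=B_r\to\cdots\to B_0$ be as in Theorem C. Then the total space of every \textup{(E)}-fibration over $B$ satisfies \textup{(E)}. If $B_0=\Spec k$, then $B$ is admissible.
\end{thm}

\begin{proof}
The group, the homogeneous space and the birational map attached to the generic fibre of $B_i\to B_{i-1}$ spread out over a dense open subset of $B_{i-1}$. Above a smaller open subset, all fibres are birational to homogeneous spaces of connected linear groups. When $B_0=\Spec k$, Theorem \ref{t:hom} and Proposition \ref{p:towers} show by induction that every $B_i$ is admissible.

Now let $B_0$ be a curve, and let $X\to B$ be an (E)-fibration. The composite $X\to B_0$ is a fibration. For all but finitely many closed points $c\in B_0$, the fibre $B_c$ is a tower of the kind just treated over $k(c)$, and $X_c\to B_c$ is an (E)-fibration. For these points $X_c$ satisfies (E), and we conclude by Theorem \ref{t:HW16}.
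\end{proof}

\subsection{Descent}

We prove Theorem B in a form that allows the torsor to be geometrically disconnected.

\begin{thm}\label{t:descent}
Let $G$ be a linear algebraic group over $k$, and let $Y\to X$ be a $G$-torsor over a smooth geometrically integral $k$-variety. Suppose that
\begin{itemize}
\item[-] the connected components of $Y_{\bar k}$ are rationally connected,
\item[-] for every finite extension $L/k$ and every $G$-torsor $P$ over $L$, those connected components of ${}_PY$ which are geometrically connected over $L$ satisfy \textup{(E)}.
\end{itemize}
Then $X$ satisfies \textup{(E)}.
\end{thm}

\begin{proof}
Let $\pi_0(Y)$ be the finite étale $k$-scheme of connected components of $Y$. Since $X_{\bar k}$ is connected, $G(\bar k)$ acts transitively on $\pi_0(Y)(\bar k)$. Therefore
$$B=(\pi_0(Y)\times\GL_n)/G$$
is a homogeneous space of $\GL_n$. It is finite étale over $B_G$, with fibre $\pi_0({}_{P_b}Y)$ above a point $b$.

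The right-hand map of \eqref{e:W} factors through a morphism $W\to B$. Its geometric fibres are components of $Y$, so it is a fibration. Its fibre above an $L$-point is a component of a twist of $Y$ that is geometrically connected over $L$. Hence $W\to B$ is an (E)-fibration, and $W$ satisfies (E) by Theorem \ref{t:hom}. Since $W\to X$ has a rational section, Lemma \ref{l:transfer} with $d=1$ gives $h(X)=0$.
\end{proof}

\subsection{Some remarks on this section}

\begin{rem}
Take for $G$ a finite constant group in Theorem \ref{t:descent}. The theorem then applies to every connected Galois étale cover of $X$ that is rationally connected over its field of constants. The corresponding cover of $X_{\bar k}$ need not have a model over $k$. These are the finite descent types of \cite{HW24}.
\end{rem}

\begin{rem}
In Theorem A the hypothesis concerns the fibres above all $L$-points, that is, the closed fibres together with their finite scalar extensions. In Theorem \ref{t:HW16} the closed fibres suffice. The extensions enter through Proposition \ref{p:covers}, and they are harmless in the applications below.
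\end{rem}

\begin{rem}
We prove nothing about rational points, for which Lemma \ref{l:transfer} has no counterpart. The descent conjecture for rational points, applied to $\GL_n\to B_F$, would solve the inverse Galois problem; see \cite{WitPC}.
\end{rem}

\section{Some applications}\label{s:appl}

\noindent\textbf{Towers of homogeneous spaces}

Applying Theorem \ref{t:towers} to the identity map of $B$ gives the following.

\begin{cor}\label{c:towers}
Let $B=B_r\to\cdots\to B_0=\Spec k$ be dominant morphisms of varieties. Suppose that each generic fibre is birational to a homogeneous space of a connected linear algebraic group. Then $B$ satisfies \textup{(E)}.
\end{cor}

For instance, (E) holds for every bundle of quadrics of positive dimension, of Severi--Brauer varieties or of torsors under tori over $\GL_n/F$. The finite group $F$ and the degenerate fibres are arbitrary. The case $r=1$ is Theorem \ref{t:HW20}, and the case where $r=2$ and $B_1$ is rational follows from \cite{HW16} and \cite{HW20}.

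\bigskip
\noindent\textbf{Double quotients}

We call an action \emph{generically free} if some dense stable open subset is a torsor over a variety. That variety is called the quotient; it is well defined up to birational equivalence.

\begin{cor}\label{c:biquot}
Let $V$ be a homogeneous space of a connected linear algebraic group $H$ over $k$. Let $G\subset H$ be a closed subgroup acting generically freely on $V$. Then the quotient of $V$ by $G$ is admissible. In particular it satisfies \textup{(E)}.
\end{cor}

\begin{proof}
The twist of $V$ by a $G$-torsor is a homogeneous space of the corresponding inner form of $H$, so it is admissible by Theorem \ref{t:hom}. Apply Lemma \ref{l:twist} and Proposition \ref{p:BG}.
\end{proof}

\bigskip
\noindent\textbf{Quotients of hypersurfaces}

By the circle method, a smooth hypersurface of degree $d\geqslant3$ in $\P^n$ over a number field satisfies the Hasse principle and weak approximation when $n+1>(d-1)2^d$. This is due to Birch over $\Q$ and to Skinner in general (\cite{Ski}; see also \cite{FM}).

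\begin{cor}\label{c:hyp}
Let $Y\subset\P^n_k$ be a smooth hypersurface of degree $d\geqslant3$, with $n+1>(d-1)2^d$. Let $F$ be a finite $k$-subgroup of $\mathrm{PGL}_{n+1}$ preserving $Y$. Then $Y/F$ satisfies \textup{(E)}.
\end{cor}

\begin{proof}
The variety $Y$ is Fano, hence rationally connected \cite[V.2.13]{Kol}. The action of $F$ is faithful, hence generically free. A twist $Y'$ of $Y$ lies in a Severi--Brauer variety.

Suppose that $Y'$ has an adelic point over a finite extension $K$ of its field of definition. The Severi--Brauer variety then splits over $K$, so $Y'_K$ is a smooth hypersurface of degree $d$ in $\P^n_K$. Its rational points are therefore dense in its adelic points. By Theorem \ref{t:Liang}(ii), $Y'$ satisfies (E). We conclude by Theorem \ref{t:descent}.
\end{proof}

\bigskip
\noindent\textbf{Quotients of powers}

Say that a smooth projective rationally connected variety satisfies (E) \emph{permanently} if it does so over every finite extension of its ground field. This property is preserved by products, by Liang \cite{Lia23}. It is also preserved by Weil restriction, by Theorem 1.3 of Balestrieri's preprint \cite{Bal}. These two results are used only in the next statement.

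\begin{cor}
Let $X$ be a smooth projective rationally connected $k$-variety that satisfies \textup{(E)} permanently. Then $X^n/F$ satisfies \textup{(E)} for every subgroup $F$ of the symmetric group $S_n$.
\end{cor}

\begin{proof}
We may assume $\dim X>0$, so that $F$ acts generically freely on $X^n$. An $F$-torsor over a finite extension $L/k$ determines an étale algebra $\prod_iL_i$ of degree $n$ over $L$. The corresponding twist of $X^n$ is $\prod_iR_{L_i/L}(X_{L_i})$, which satisfies (E) by the two results above. Apply Theorem \ref{t:descent}.
\end{proof}

For $F=S_n$ this is the rationally connected case of \cite[Theorem 1.2]{Bal}.

\end{document}
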